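\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{Wehler K3 surfaces: elliptic fibrations and Diophantine subsets of $\mathbb R(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $K$ be a field. A subset of $K^n$ is \emph{Diophantine} if it is the projection of the set of $K$-solutions of a finite system of polynomial equations with coefficients in $K$. A basic problem is to decide which subrings of $K$ are Diophantine. For $K=\mathbb Q$, a Diophantine definition of $\mathbb Z$ was recently announced in \cite{BB26}. The field $\mathbb R(t)$ behaves differently: Denef \cite{Den78} showed that $\mathbb Z$ is Diophantine in it, while Koll\'ar \cite[Corollary 1]{Kol08} proved that $\mathbb R[t]$ is not.

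Koll\'ar's method produces poles on the members of a large Diophantine set, but these poles need not be real. So what happens if only real poles are forbidden? Since positivity can be expressed by sums of squares, the following sets are Diophantine in $\mathbb R(t)$:
\begin{itemize}
\item the functions which are regular at a given real point;
\item the functions which are bounded on $\mathbb R$;
\item the functions with no pole in $\mathbb R$ and a pole of order at most $n$ at infinity, for each fixed $n$.
\end{itemize}
This led Koll\'ar to ask whether the ring $\mathbb R[t]_{\mathbb R}$ of \emph{all} rational functions without poles in $\mathbb R$ is Diophantine \cite[Question 8]{Kol08}. To our knowledge the question has remained open. The difficulty is that one system of equations must allow poles of every order at one point, and no pole at any real point nearby.

In this paper we show that the answer is yes.

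\begin{thm}(Theorem \ref{thm: rings})
\label{thm: intro rings}
Let $A\subset \mathbb P^1(\mathbb R)$ be a finite union of points and intervals. Then the ring of rational functions without poles in $A$ is Diophantine in $\mathbb R(t)$. In particular $\mathbb R[t]_{\mathbb R}$ is Diophantine in $\mathbb R(t)$.
\end{thm}

The proof goes through a second statement. It says that the valuation at a real point is Diophantine as an integer valued function.

\begin{thm}(Theorem \ref{thm: order})
\label{thm: intro order}
There are $h_1,h_2,\ldots\in \mathbb R(t)$ with $\ord_0 h_n=n$ such that the set $\{(n,h_n) : n\geq 1\}$ is Diophantine in $\mathbb R(t)$. Consequently the graph of $\ord_0\colon \mathbb R(t)^*\rightarrow \mathbb Z$ is Diophantine.
\end{thm}

The functions $h_n$ come from rational points on a Wehler surface, that is, a K3 surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$. Such a surface has three elliptic fibrations, each with a natural translation. Iterated commutators of two of these translations move a point $p$ to points which are $t$-adically as close to $p$ as we like. For a Diophantine definition one must also know that there are no other points near $p$. This is our main geometric result.

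\begin{thm}(Theorem \ref{thm: points})
\label{thm: intro points}
There are a Wehler surface $X$ over $\mathbb R(t)$ and a point $p\in X(\mathbb R(t))$ with the following property. The points $P\in X(\mathbb C(t))$ with $P(0)=p(0)$ form exactly one orbit of the group generated by the three covering involutions of $X$.
\end{thm}

\begin{rmk}
As in \cite{Kol08}, equations may have arbitrary coefficients in $\mathbb R(t)$. Ours involve transcendental real numbers, and we make no claim about $\mathbb Q(t)$.
\end{rmk}

Producing rational points by alternating between two elliptic fibrations is an old idea, see Swinnerton-Dyer \cite{Sw68}. For the automorphisms of Wehler surfaces we refer to \cite{Weh88} and \cite{CO15}. Free products of involutions fixing a divisor pointwise appear in work of Blanc \cite{Bla08}, and iterated commutators are a standard way to approach the identity, as in \cite{Ghy93}. Reading off integers from the values of a rational point is Denef's technique. Finally, the principle that sections over a very general curve come from the ambient variety is due to Graber, Harris, Mazur and Starr \cite{GHMS}. We need a form of it for rational curves which accounts for every section, and we prove this in Section~\ref{sec: lifting}. In Section~\ref{sec: net} we construct the surface and its automorphisms. Theorem~\ref{thm: intro points} is proved in Section~\ref{sec: points}, and Theorems \ref{thm: intro rings} and \ref{thm: intro order} in Section~\ref{sec: definitions}.

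\section{Generalities}
\label{sec: general}

\subsection{Diophantine sets}

Diophantine subsets of $\mathbb R(t)^n$ are stable under finite unions, finite intersections, projections and automorphisms of the field $\mathbb R(t)$. The condition $f\neq 0$ is Diophantine. We write $f\geq g$ if $f(a)\geq g(a)$ for all but finitely many $a\in \mathbb R$.

\begin{lemma}
\label{lemma: basic}
Fix $a\in \mathbb R$. The following conditions on $f,b\in \mathbb R(t)$ are Diophantine:
\begin{enumerate}
\item $b\in \mathbb R$;
\item $f\geq 0$;
\item $f$ is regular at $a$;
\item $f$ is regular at $a$, $b\in\mathbb R$ and $f(a)=b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition (1) says that $b^3+c^3=1$ for some $c$, and (2) says that $f$ is a sum of two squares. Condition (3) holds if and only if there is $c\in \mathbb R$ with
\[
c+f^2\bigl(c(t-a)^2-2\bigr)\geq 0.
\]
Indeed, this inequality fails near $a$ if $f$ has a pole there. If $f^2\leq B$ on $[a-\delta,a+\delta]$, it holds for $c\geq \max(2B,2\delta^{-2})$. For (4), apply (3) to $(f-b)/(t-a)$.
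\end{proof}

\begin{thm}(Denef \cite{Den78})
\label{thm: denef}
The subset $\mathbb Z$ is Diophantine in $\mathbb R(t)$.
\end{thm}

One real coefficient can store any set of integers.

\begin{lemma}
\label{lemma: subsets}
Every subset of $\mathbb Z^r$ is Diophantine in $\mathbb R(t)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm: denef} and the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat70}, every computable function on $\mathbb Z^r$ with integer values has Diophantine graph. It is therefore enough to treat a set $S$ of positive integers. Put $\rho=\sum_{n\in S}4^{-n}$. A positive integer $n$ lies in $S$ if and only if $0\leq 4^n\rho-(2j+1)\leq 1/2$ for some $j\in \mathbb Z$.
\end{proof}

\subsection{K3 surfaces}

We recall some standard facts; a general reference is \cite{Huy16}.

\begin{lemma}
\label{lemma: K3}
Let $X$ be a K3 surface over a field $F$ of characteristic zero, let $F'/F$ be a field extension, and let $f\colon X_{F'}\dashrightarrow X_{F'}$ be a rational map with domain of definition $U$.
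\begin{enumerate}
\item A curve on $X_{F'}$ whose geometric components are rational is contained in a curve defined over $F$.
\item If the image of $f$ is a curve, then this curve is geometrically rational.
\item If $f$ is dominant, then $H^0(U,f^*T_X)=0$.
\item If $f$ is birational, then it is an automorphism. If moreover it fixes an ample class, then it has finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
A rational curve which is not defined over $\overline F$ moves in a family. As $X$ is not uniruled, this gives (1). Assertion (2) holds because $X$ has no nonzero regular $1$-form. In (3), the pullback of a nonzero regular $2$-form is again a nonzero regular $2$-form, so it vanishes nowhere and $f$ is \'etale on $U$. Thus $f^*T_X\cong T_U$. The complement of $U$ is finite and $X$ has no nonzero vector field, which proves (3). For (4), use that $X$ is minimal and that a polarized K3 surface has finitely many automorphisms.
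\end{proof}

\subsection{Markoff triples}

Let $\mathsf W=\mathbb Z/2*\mathbb Z/2*\mathbb Z/2$, with generators $s_1,s_2,s_3$. It acts on the integral solutions of $x^2+y^2+z^2=xyz$. The generator $s_1$ replaces $x$ by $yz-x$, and $s_2$, $s_3$ act in the same way on $y$, $z$.

\begin{lemma}
\label{lemma: markoff}
The stabilizer of $(3,3,3)$ in $\mathsf W$ is trivial.
\end{lemma}
\begin{proof}
Apply a reduced word letter by letter. We claim that all coordinates stay at least $3$, and that the one just changed is strictly the largest. The first letter changes a $3$ into a $6$. If, say, $x$ was changed last and $s_2$ is applied next, then $xz-y\geq 3x-y>x$. The claim follows by induction.
\end{proof}

\section{Lifting rational curves}
\label{sec: lifting}

In this section we show that a sufficiently general rational curve in $\mathbb P^n$ lifts to a family of non-uniruled varieties only when the family is birationally trivial. By convention, a point is not uniruled.

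\subsection{An adjunction lemma}

The next argument is in the spirit of adjunction theory, compare \cite{Hor10}.

\begin{lemma}
\label{lemma: adjunction}
Let $W$ be a smooth complex projective variety and $g\colon W\rightarrow \mathbb P^n$ a surjective morphism. Assume that no component of a very general fiber of $g$ is uniruled, and let $D=g^*\mathcal O(1)$. Then either $K_W+nD$ is pseudo-effective, or $W$ is birational over $\mathbb P^n$ to $\mathbb P^n\times T$ for some variety $T$ which is not uniruled.
\end{lemma}
\begin{proof}
Suppose that $K_W+nD$ is not pseudo-effective. As $D$ is base point free, $nD$ is $\mathbb Q$-linearly equivalent to a klt boundary. By \cite[Corollary 1.3.3]{BCHM} there is a birational contraction $W\dashrightarrow W'$ onto a $\mathbb Q$-factorial variety with a Mori fiber space structure $W'\rightarrow T$, such that $-(K_{W'}+nD')$ is ample over $T$. Here $D'$ is the pushforward of $D$. It is effective and the relative Picard number is one, so $D'$ is nef over $T$. Let $Z_0$ be a very general fiber of $W'\rightarrow T$. Then $\dim Z_0\geq 1$, and
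\begin{equation}
\label{eq: ample}
-(K_{W'}+jD')|_{Z_0} \text{ is ample for } 0\leq j\leq n.
\end{equation}

Let $U\subset W'$ be a dense open set over which $W\dashrightarrow W'$ is an isomorphism. Let $Y$ be the closure of $g(Z_0\cap U)$ and put $e=\dim Y$. Choose very general hyperplanes $\Pi_1,\ldots,\Pi_e$. Inductively, let $Z_j$ be the normalization of the closure in $Z_{j-1}$ of a component of the divisor cut out by $\Pi_j$ on the part of $Z_{j-1}$ lying over $U$. By Bertini's theorems this divisor is reduced, and it is irreducible for $j<e$. We claim that
\begin{equation}
\label{eq: different}
(K_{W'}+jD')|_{Z_j}\sim_{\mathbb Q}K_{Z_j}+\Delta_j \quad\text{with } \Delta_j\geq 0.
\end{equation}
For $j=0$ take $\Delta_0=0$. For $j\geq 1$, the member of $|D'|$ given by $\Pi_j$ pulls back to an effective $\mathbb Q$-Cartier divisor on $Z_{j-1}$. It contains the image of $Z_j$ with coefficient one, and this image is not a component of $\Delta_{j-1}$. So \eqref{eq: different} follows from adjunction and the effectivity of the different \cite[Section 4.1]{Kol13}.

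If $\dim Z_0>e$, then $Z_e$ has positive dimension. By \eqref{eq: ample} and \eqref{eq: different}, its canonical class is negative on general complete intersection curves, so $Z_e$ is uniruled by \cite{MM86}. The varieties $Z_e$ pass through very general points and are contracted by $g$. This contradicts our assumption on the fibers.

Hence $\dim Z_0=e\geq 1$, and $Z=Z_{e-1}$ is a smooth curve. By \eqref{eq: different} and \eqref{eq: ample},
\[
-2\leq \bigl(K_{W'}+(e-1)D'\bigr)\cdot Z<-(n-e+1)\,D'\cdot Z.
\]
Counting the points cut out by $\Pi_e$ gives $D'\cdot Z\geq \deg Y\cdot \deg(Z_0\dashrightarrow Y)$. It follows that $e=n$ and that $Z_0\dashrightarrow \mathbb P^n$ is birational. Thus $W\dashrightarrow \mathbb P^n\times T$ is birational. Finally $T$ is birational to a very general fiber of $g$, so it is not uniruled.
\end{proof}

\subsection{General rational curves}

From now on $k=\overline{\mathbb Q}\subset \mathbb C$. Let $x_1,\ldots,x_n\in \mathbb C(t)$ be algebraically independent over $k$. They define a morphism
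\[
\varphi=(1:x_1:\cdots:x_n)\colon \mathbb P^1_{\mathbb C}\rightarrow \mathbb P^n_{\mathbb C}
\]
of some degree $N$. We denote by $d(\varphi)$ the dimension of the closure over $k$ of the point $[\varphi]$ of $\mathrm{Hom}(\mathbb P^1,\mathbb P^n)$. The comparison of dimensions below is the one used in geometric Manin's conjecture, see \cite{LT19}.

\begin{prop}
\label{prop: lifting}
Let $E=k(x_1,\ldots,x_n)$ and let $Q\subset \mathbb C(t)$ be the function field of an integral $E$-variety of dimension $r$, none of whose geometric components is uniruled. Assume that $d(\varphi)>n(N+1)+r$. Then there is a variety $T$ over $k$, of dimension $r$ and not uniruled, such that $Q\cong k(\mathbb P^n\times T)$ over $E$.
\end{prop}
\begin{proof}
Choose a smooth projective model $W$ of $Q$ over $k$ with a morphism $g\colon W\rightarrow \mathbb P^n$ inducing $E\subset Q$. The inclusion $Q\subset \mathbb C(t)$ gives a lift $\psi\colon \mathbb P^1_{\mathbb C}\rightarrow W_{\mathbb C}$ of $\varphi$. Let $S$ be the closure of $[\psi]$ over $k$ in $\mathrm{Hom}(\mathbb P^1,W)$. The generic point of $\mathbb P^1_{\mathbb C}$ maps to the generic point of $W$, so the evaluation map $\mathbb P^1\times S\rightarrow W$ is dominant. Therefore $\psi$ is free \cite[II.3.10]{Kol96}, and
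\[
d(\varphi)\leq \dim S\leq h^0(\psi^*T_W)=-\deg \psi^*K_W+n+r.
\]
If $K_W+nD$ were pseudo-effective, it would have nonnegative degree on the free curve $\psi$. Then $-\deg\psi^*K_W\leq nN$, against our assumption. By Lemma~\ref{lemma: adjunction}, $W_{\mathbb C}$ is birational over $\mathbb P^n$ to $\mathbb P^n\times T$ with $T$ not uniruled. The projection to $T$ is the maximal rationally connected fibration of $W$, so it is defined over $k$.
\end{proof}

\section{A net of Wehler surfaces}
\label{sec: net}

\subsection{The surface}

Put
\[
G=x+y+z, \qquad M=x^2+y^2+z^2-xyz.
\]
We view them as forms of degree $(1,1,1)$ and $(2,2,2)$ on $(\mathbb P^1)^3$. Fix a form $H$ of degree $(2,2,2)$ with rational coefficients such that:
\begin{itemize}
\item the surface $H=0$ is smooth, and its three projections to $(\mathbb P^1)^2$ are finite;
\item the curve $G=H=0$ is geometrically integral;
\item the coefficient of $x^2y^2$ in $H$ is nonzero, and $G^2$, $M$, $H$ are linearly independent.
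\end{itemize}
A general $H$ has these properties. Let $u$ be a fourth variable and set
\[
L=M+uH,\qquad \lambda=-G^2/L,\qquad F=k(\lambda,u),\qquad E=k(x,y,z,u).
\]
Then $E$ is the function field of the surface
\[
X\colon\quad G^2+\lambda(M+uH)=0
\]
in $(\mathbb P^1)^3_F$. This is the generic member of the net spanned by $G^2$, $M$ and $H$. By the choice of $H$, it is a smooth K3 surface, its projections to $(\mathbb P^1)^2$ are finite, and the curve $B=X\cap\{G=0\}$ is geometrically integral.

Let $\sigma_1,\sigma_2,\sigma_3$ be the covering involutions of these projections, where $\sigma_1$ changes only $x$, $\sigma_2$ only $y$ and $\sigma_3$ only $z$. They are defined over $\mathbb Q(\lambda,u)$. We denote by $\Gamma$ the group they generate, and we let $\mathsf W$ act on $X$ by $s_i\mapsto \sigma_i$.

Let $e_1,e_2,e_3$ be the fiber classes of the three elliptic fibrations $x,y,z\colon X\rightarrow \mathbb P^1$. We have $e_i^2=0$ and $e_i\cdot e_j=2$ for $i\neq j$. Since the projections are finite, for $\{i,j,l\}=\{1,2,3\}$ we have
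\begin{equation}
\label{eq: reflection}
\sigma_i^*e_i=-e_i+2e_j+2e_l,\qquad \sigma_i^*e_j=e_j.
\end{equation}

\begin{lemma}
\label{lemma: picard}
The Picard group of $X$ over $F$ is freely generated by $e_1,e_2,e_3$.
\end{lemma}
\begin{proof}
The surface $X\setminus B$ is the generic fiber of the morphism $(\lambda,u)$ from the open subset $\{GL\neq 0\}$ of $(\mathbb P^1)^3\times \mathbb A^1$ to $\mathbb A^2$. So its Picard group is generated by the $e_i$. The prime divisor $B$ has class $e_1+e_2+e_3$. Hence the $e_i$ generate $\Pic(X)$, and they are independent because their intersection matrix is nondegenerate.
\end{proof}

\subsection{Self-maps fixing the double member}

Let $\mathcal O=k[x,y,z,u]_{(G)}$. It is a discrete valuation ring of $E$, with maximal ideal $\mathfrak m=(G)$ and residue field $\kappa=k(y,z,u)$. The function $L$ is a unit in $\mathcal O$, so $\lambda$ has order two.

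We say that a dominant rational map $f\colon X\dashrightarrow X$ over $F$ is \emph{inertial} if $f^*x-x$, $f^*y-y$ and $f^*z-z$ lie in $\mathfrak m$. Equivalently, $f^*$ preserves $\mathcal O$ and $\mathfrak m$ and acts trivially on $\kappa$.

Substituting $x=G-y-z$, the equation of $X$ takes the form
\[
(1+\lambda c_2)G^2+\lambda c_1G+\lambda c_0=0, \qquad c_i\in k[y,z,u].
\]
Its two roots are $G$ and $\sigma_1^*G$, so their sum lies in $\mathfrak m^2$. The same holds for $\sigma_2$ and $\sigma_3$. Thus, modulo $\mathfrak m^2$,
\begin{equation}
\label{eq: first order}
\sigma_i^*G\equiv -G,\qquad \sigma_1^*x\equiv x-2G,\qquad \sigma_2^*y\equiv y-2G,\qquad \sigma_3^*z\equiv z-2G.
\end{equation}
In particular every element of $\Gamma$ is inertial. The converse also holds.

\begin{prop}
\label{prop: inertial}
Every inertial map $f\colon X\dashrightarrow X$ belongs to $\Gamma$.
\end{prop}
\begin{proof}
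We first show that $f$ has degree one. Let $\omega$ be the residue on $X$ of $dx\wedge dy\wedge dz/(G^2+\lambda L)$. Then $f^*\omega=c\,\omega$ with $c\in F^*$. Integrating $\omega\wedge\overline\omega$ on a general complex member of the net gives $|c(\lambda,u)|^2=\deg f$. A rational function of constant modulus is constant, so $c\in k$.

Now view $f$ as a rational self-map of $\mathbb A^4$ which preserves $\lambda$ and $u$. It multiplies by $c$ the form
\[
\Omega=\omega\wedge d\lambda\wedge du=\pm\frac{dG\wedge dy\wedge dz\wedge du}{L}.
\]
From $f^*\lambda=\lambda$ we get $(f^*G)^2=G^2f^*L/L$, hence $f^*G\equiv \pm G$ modulo $\mathfrak m^2$. Since $f^*$ fixes $y$, $z$ and $L$ modulo $\mathfrak m$, it follows that $f^*\Omega\equiv\pm\Omega$ modulo $\mathfrak m$. So $c=\pm1$ and $\deg f=1$. By Lemma~\ref{lemma: K3}, $f$ is an automorphism.

Put $e=e_1+e_2+e_3$. By Lemma~\ref{lemma: picard} we can write $f^*e=\sum a_ie_i$ with $a_i\in \mathbb Z$, and $4\sum a_i=e\cdot f^*e>0$. Replacing $f$ by $f\gamma$ with $\gamma\in \Gamma$, we may assume that $\sum a_i$ is minimal. By \eqref{eq: reflection}, applying $\sigma_i^*$ changes this sum by $2a_i$, so all $a_i\geq 0$. The equality $(f^*e)^2=12$ reads $a_1a_2+a_1a_3+a_2a_3=3$. Hence $(a_1,a_2,a_3)$ is $(1,1,1)$ or a permutation of $(1,3,0)$. The second case is impossible, because $e\cdot\Pic(X)=4\mathbb Z$ while $(e_1+3e_2)\cdot e_2=2$. Thus $f^*e=e$, and $f$ has finite order.

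The only classes $v\in\Pic(X)$ with $v^2=0$ and $v\cdot e=4$ are the $e_i$, so $f^*$ permutes them. Therefore
\[
f^*x=\frac{ax'+b}{c'x'+d}
\]
for some $x'\in\{x,y,z\}$, with $a,b,c',d$ in $\mathcal O\cap F=k(u)[\lambda]_{(\lambda)}$ and not all divisible by $\lambda$. We have $(c'x'+d)x=ax'+b$ in $\kappa$. Any two of $x,y,z$ are algebraically independent over $k(u)$ in $\kappa$. So $x'=x$, and the matrix of coefficients is congruent modulo $\lambda$ to a nonzero scalar matrix. In residue characteristic zero, an element of finite order of $\mathrm{PGL}_2$ which is congruent to the identity is trivial. Hence $f^*x=x$. The same argument applies to $y$ and $z$, so $f$ is the identity.
\end{proof}

\subsection{Two elliptic fibrations}

We consider the automorphisms $\alpha=\sigma_1^*\sigma_2^*$ and $\beta=\sigma_1^*\sigma_3^*$ of $E$. The first is a translation along the fibers of $z$ and the second is a translation along the fibers of $y$.

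\begin{prop}
\label{prop: commutators}
For every $n\geq 1$ there is $\gamma_n\in \Gamma$ such that $\gamma_n^*z-z$ has order exactly $n$ in $\mathcal O$.
\end{prop}
\begin{proof}
Say that an automorphism $g$ of $\mathcal O$ has \emph{level} $n\geq1$ if $(g-1)\mathfrak m^j\subset \mathfrak m^{j+n}$ for all $j\geq 0$. Then $g-1$ induces a derivation $\delta_g$ of degree $n$ of the graded ring $\bigoplus_j \mathfrak m^j/\mathfrak m^{j+1}=\kappa[G]$. If $g'$ has level $n'$, the identity
\[
g'gg'^{-1}g^{-1}-1=\bigl((g'-1)(g-1)-(g-1)(g'-1)\bigr)g'^{-1}g^{-1}
\]
shows that the commutator has level $n+n'$ and induces $[\delta_{g'},\delta_g]$.

By \eqref{eq: first order}, $\alpha$ and $\beta$ have level $1$. Writing $\partial=\delta_\alpha$, we have
\[
\partial y=2G,\qquad \partial z=\partial u=0,\qquad \delta_\beta z=2G.
\]
Put $g_1=\beta$ and $g_{n+1}=\alpha g_n\alpha^{-1}g_n^{-1}$. Then $g_n=\gamma_n^*$ for some $\gamma_n\in\Gamma$, and $g_n$ has level $n$. As $\partial z=0$, we get $\delta_{g_{n+1}}z=\partial(\delta_{g_n}z)$, and so $\delta_{g_n}z=\partial^ny$. It remains to see that $\partial^ny\neq 0$ for all $n$.

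Let $q\in k(z,u)[y]$ be the image of $L$ in $\kappa$. It has degree $4$ in $y$, since $H$ contains the monomial $x^2y^2$. The initial form $\ell=-G^2/q$ of $\lambda$ satisfies $\partial \ell=0$, because $\alpha$ fixes $\lambda$. This gives $\partial G=-\ell q'$, where the prime denotes the derivative in $y$. Hence, for $\phi\in k(z,u)[y]$,
\[
\partial^2\phi=-\ell\,(2q'\phi'+4q\phi'').
\]
If $\phi$ has degree $d\geq 1$, the polynomial in brackets has degree $d+2$, as $8d+4d(d-1)\neq0$. By induction $\partial^{2j}y\neq 0$ for all $j$, which proves the proposition.
\end{proof}

\begin{rmk}
One translation would not suffice here. For $j\neq 0$, the element $\alpha^jy-y$ has initial form $2jG$, so its order is always one.
\end{rmk}

\section{Rational points over $\mathbb R(t)$}
\label{sec: points}

\subsection{The curve}

Consider the $5$-tuples $(a_0,\ldots,a_4)$ of polynomials in $t$ of degree at most $8$ such that
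\[
a_1(0)+a_2(0)+a_3(0)=0,\qquad a_1(1)=a_2(1)=a_3(1)=3a_0(1),\qquad a_4(1)=0.
\]
They form a vector space of dimension $40$ defined over $\mathbb Q$. We fix a real point of it whose coordinates in a rational basis are algebraically independent. It defines a morphism $\varphi=(a_0:\cdots:a_4)\colon \mathbb P^1\rightarrow \mathbb P^4$ of degree $8$ with
\begin{equation}
\label{eq: 39}
d(\varphi)=39.
\end{equation}
The point $\varphi(2)$ is generic in $\mathbb P^4$ over $k$, so the functions $a_i/a_0$, $1\leq i\leq 4$, are algebraically independent over $k$. We embed $E$ in $\mathbb C(t)$ by
\[
(x,y,z,u)=(a_1/a_0,\,a_2/a_0,\,a_3/a_0,\,a_4/a_0).
\]
In this way $X$ becomes a surface defined over $\mathbb R(t)$, with the point $p=(x,y,z)\in X(\mathbb R(t))$.

The point $\varphi(0)$ is generic over $k$ in the hyperplane $G=0$, and $G(p)$ has a simple zero at $t=0$. So $\ord_0$ restricts on $E$ to the valuation of $\mathcal O$, and evaluation at $t=0$ embeds $\kappa$ in $\mathbb C$. At $t=1$ we have $p(1)=(3,3,3)$, and both $u$ and $1/\lambda=-L/G^2$ vanish.

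\subsection{The points near $p$}

\begin{thm}
\label{thm: points}
We have $\{P\in X(\mathbb C(t)) : P(0)=p(0)\}=\Gamma\cdot p$.
\end{thm}
\begin{proof}
The orbit is contained in the left hand side because the elements of $\Gamma$ are inertial. Conversely let $P\in X(\mathbb C(t))$ satisfy $P(0)=p(0)$. In particular the three coordinates of $P$ are finite.

We first check that these coordinates and $u$ are algebraically independent over $k$. Otherwise $\Theta(P,u)=0$ for some irreducible $\Theta\in k[x,y,z,u]$. Evaluating at $t=0$, we see that $\Theta$ vanishes at a generic point of $\{G=0\}$, so it is proportional to $G$. Then $G(P)=0$, and the equation of $X$ gives $L(P,u)=0$. This is false at $t=0$. We conclude that
\begin{equation}
\label{eq: generic}
P \text{ lies on no curve in $X$ defined over $F$.}
\end{equation}

Let $Z$ be the closure of $P$ in $X_E$, put $r=\dim Z\leq 2$, and let $Q=E(P)$ be its function field. By \eqref{eq: generic} and Lemma~\ref{lemma: K3}(1), the geometric components of $Z$ are not rational curves. So they are points, curves of positive genus, or the K3 surface itself, and they are not uniruled. Since $39>4\cdot 9+2$, Proposition~\ref{prop: lifting} applies. We obtain $Q=k(\mathbb P^4\times T)$, where $T$ has dimension $r$ and is not uniruled.

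Suppose that $r=2$. Then $(p,P)$ is the generic point of $X\times_FX$. The equation $G^2+\lambda M+(\lambda u)H=0$, written at $p$ and at $P$, is a linear system in $\lambda$ and $\lambda u$. Its determinant is nonzero, because $M/H$ is not constant on $X$. Hence $Q=k(p,P)$. This field has transcendence degree $6$ over $k$, so it is purely transcendental. Then $T$ is a unirational surface, a contradiction.

Suppose that $r=1$, and let $F'=k(T)(\lambda,u)$. Then $Q$ is the function field of $X_{F'}$, and $P$ defines a rational map $f\colon X_{F'}\dashrightarrow X_{F'}$. It is not constant, by \eqref{eq: generic} and because $F'/F$ has transcendence degree one. Its image is not a curve, by \eqref{eq: generic} and Lemma~\ref{lemma: K3}(1),(2). So $f$ is dominant. Choose a nonzero derivation of $F'$ over $F$ and extend it to the derivation $\theta$ of $Q$ which vanishes on $E$. Applying $\theta$ to $f$ gives a section of $f^*T_X$ on the domain of definition of $f$, and this section is zero by Lemma~\ref{lemma: K3}(3). Thus $\theta$ vanishes on $E(P)=Q$, a contradiction.

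Therefore $r=0$ and $Q=E$. This means that $P=f(p)$ for a rational map $f\colon X\dashrightarrow X$ over $F$, which is dominant by \eqref{eq: generic}. The condition $P(0)=p(0)$ says that $f$ is inertial. By Proposition~\ref{prop: inertial} we have $f\in\Gamma$.
\end{proof}

The fiber at $t=1$ is the Markoff surface, and it labels the points of this orbit by integers.

\begin{prop}
\label{prop: label}
For $w\in \mathsf W$, the coordinates of $w(p)$ lie in $\mathbb R(t)$ and are regular at $t=1$, with value $w(3,3,3)$. The map $P\mapsto P(1)$ is an injection of $\Gamma\cdot p$ into $\mathbb Z^3$.
\end{prop}
\begin{proof}
Write the equation of $X$ as $\lambda^{-1}G^2+M+uH=A_2x^2+A_1x+A_0$, where the $A_i$ are polynomials in $y$ and $z$. Their coefficients lie in $\mathbb R(t)$ and are regular at $t=1$, where $A_2$ and $A_1$ specialize to $1$ and $-yz$. The involution $\sigma_1$ sends $x$ to $-A_1/A_2-x$. So it preserves the points whose coordinates are regular at $t=1$, and it acts on their values as $s_1$. The same holds for $\sigma_2$ and $\sigma_3$. This proves the first assertion, and the second follows from Lemma~\ref{lemma: markoff}.
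\end{proof}

\section{Diophantine definitions}
\label{sec: definitions}

\subsection{The order of vanishing}

Let $\gamma_n$ be as in Proposition~\ref{prop: commutators} and put
\[
h_n=\gamma_n^*z-z\in \mathbb R(t),\qquad m_n=\gamma_n(p)(1)\in \mathbb Z^3.
\]

\begin{thm}
\label{thm: order}
We have $\ord_0h_n=n$, and the set $\{(n,h_n):n\geq 1\}$ is Diophantine in $\mathbb R(t)$. So is the graph of $\ord_0\colon \mathbb R(t)^*\rightarrow\mathbb Z$.
\end{thm}
\begin{proof}
The first assertion is Proposition~\ref{prop: commutators}. Consider the following conditions on $n$, $h$ and $P=(P_1,P_2,P_3)\in \mathbb R(t)^3$:
\[
n\in \mathbb Z_{>0},\qquad P\in X(\mathbb R(t)),\qquad P(0)=p(0),\qquad P(1)=m_n,\qquad h=P_3-z.
\]
They are Diophantine by Lemma~\ref{lemma: basic}, and by Lemma~\ref{lemma: subsets} applied to $\{(n,m_n)\}\subset \mathbb Z^4$. By Theorem~\ref{thm: points} and Proposition~\ref{prop: label}, for each $n$ they have exactly one solution, namely $P=\gamma_n(p)$ and $h=h_n$.

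Finally, $\ord_0f=n$ if and only if there are positive integers $i,j$ with $n=i-j$ such that $fh_j/h_i$ and its inverse are both regular at $0$.
\end{proof}

\subsection{Rings of regular functions}

\begin{thm}
\label{thm: rings}
Let $A\subset \mathbb P^1(\mathbb R)$ be a finite union of points and intervals. Then the ring of rational functions without poles in $A$ is Diophantine in $\mathbb R(t)$.
\end{thm}
\begin{proof}
The set $A$ is a finite union of images of $\{0\}$ and of $(0,1]$ under elements of $\mathrm{PGL}_2(\mathbb R)$. By Lemma~\ref{lemma: basic}(3), it is therefore enough to treat $A=(0,1]$.

For each $n$ choose an integer $d_n\geq 2$ such that $h_n$ has neither zeros nor poles in $(0,\varepsilon_n]$, where $\varepsilon_n=1/d_n$. The set of triples $(n,h_n,\varepsilon_n)$ is Diophantine by Theorem~\ref{thm: order} and Lemma~\ref{lemma: subsets}. We claim that $f\in \mathbb R(t)$ has no pole in $(0,1]$ if and only if there are an integer $n\geq 1$ and real numbers $c$ and $\eta>0$ such that
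\begin{equation}
\label{eq: final}
c\geq t(\varepsilon_n-t)\,(fh_n)^2\qquad\text{and}\qquad c\geq (t-\varepsilon_n/2)(1+\eta-t)\,f^2.
\end{equation}
By Lemma~\ref{lemma: basic} this is a Diophantine condition on $f$.

Assume \eqref{eq: final}. The first inequality shows that $fh_n$ has no pole in $(0,\varepsilon_n)$. As $h_n$ does not vanish there, $f$ has no pole there either. The second shows that $f$ has no pole in $(\varepsilon_n/2,1+\eta)$. These two intervals cover $(0,1]$.

Conversely, assume that $f$ has no pole in $(0,1]$. Choose $n\geq 1$ with $n\geq-\ord_0f$, and choose $\eta>0$ such that $f$ has no pole in $[1,1+\eta]$. Then $fh_n$ is bounded on $[0,\varepsilon_n]$ and $f$ is bounded on $[\varepsilon_n/2,1+\eta]$. Outside these intervals the corresponding right hand sides in \eqref{eq: final} are not positive. Hence \eqref{eq: final} holds for $c$ large enough.
\end{proof}

\end{document}
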